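\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ol}{\overline}

\begin{document}
\title{Decay of large solutions to the defocusing, cubic Klein--Gordon equation in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We prove that the potential energy of any compactly supported, finite energy solution to the one dimensional, defocusing, cubic Klein--Gordon equation decays on hyperboloids at the linear rate. No smallness or symmetry is assumed. We also prove an interaction Morawetz estimate, which gives a global spacetime bound and uniform decay for all finite energy solutions and every power $p>1$.

\section{Introduction}
We consider real valued solutions to
\begin{equation}\label{1.1}
u_{tt}-u_{xx}+u+|u|^{p-1}u=0,\qquad (t,x)\in\mathbf R^2,\qquad p>1.
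\end{equation}
Solutions with data in $H^1\times L^2$ are global, because they conserve the energy
\begin{equation}
E(u)=\int \Big(\frac12u_t^2+\frac12u_x^2+\frac12u^2+\frac{|u|^{p+1}}{p+1}\Big)dx.
\end{equation}
The question is whether large solutions decay, and how fast. The main case is $p=3$, the massive $\phi^4$ model.

Let $\mathcal H_\rho$ be the hyperbola $t=\rho\cosh y$, $x=\rho\sinh y$. Its arclength is $d\ell=\rho\,dy$, and its unit tangent derivative is $D=\rho^{-1}\partial_y=\rho^{-1}(t\partial_x+x\partial_t)$. Any compactly supported data satisfy the hypothesis of the next theorem after a translation in time.

\begin{theorem}\label{t1.1}
Let $u$ solve $(\ref{1.1})$ with $p=3$, and suppose $(u,u_t)(t_0)\in H^1\times L^2$ is supported in $|x|\le t_0-1$. Then there is a constant $C(u)$ such that for all $\rho\ge t_0$,
\begin{equation}\label{1.3}
\int_{\mathcal H_\rho}\big(u^4+(Du)^2\big)\,d\ell\le \frac{C(u)}{\rho}.
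\end{equation}
Consequently $\|u\|_{L^r(\mathcal H_\rho)}\lesssim\rho^{\frac1r-\frac12}$ for $2\le r\le4$, and $\|u\|_{L^\infty(\mathcal H_\rho)}\lesssim\rho^{-1/3}$.
\end{theorem}

\begin{theorem}\label{t1.2}
Let $p>1$. Every finite energy solution to $(\ref{1.1})$ satisfies
\begin{equation}\label{1.4}
\iint_{\mathbf R^2}|u|^{p+5}\,dx\,dt\le C(p,E(u)),\qquad \lim_{|t|\to\infty}\|u(t)\|_{L^\infty}=0.
\end{equation}
\end{theorem}

Two earlier theories point to the rate in $(\ref{1.3})$. For small, localized data the asymptotics of the cubic equation were found in \cite{De}, \cite{LS}, \cite{HN}. The solution has amplitude $\rho^{-1/2}$ and a logarithmic phase correction. In particular, the rate for $\int u^4\,d\ell$ cannot be improved. For the defocusing, cubic Schr\"odinger equation, the analogue of $(\ref{1.3})$ holds for large data by the pseudoconformal law \cite{GV}. That law has no exact counterpart for $(\ref{1.1})$.

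Large solutions to $(\ref{1.1})$ scatter when $p>5$ \cite{N}; see \cite{IIO} for $p=5$. For the massless equation, large data decay was proved in \cite{LT} and \cite{WY}. For the Schr\"odinger equation, decay of finite energy solutions is known for all $p>1$ \cite{V}. To the best of our knowledge, for $(\ref{1.1})$ with $p<5$, neither a rate of decay for general large, localized data nor the conclusions of Theorem $\ref{t1.2}$ were previously known.\vspace{3mm}

\noindent\textbf{Remark:} Theorem $\ref{t1.1}$ gives the linear rate in $L^r$ only for $r\le4$. We do not prove the pointwise rate $\rho^{-1/2}$, or modified scattering. The constant $C(u)$ is not explicit.\vspace{3mm}

The strategy comes from Dodson's work \cite{Do} on the radial wave equation. There the equation is written in hyperbolic coordinates, and the energy is replaced by a modified energy. The errors in the derivative of the modified energy are paid for by the bulk term of a Morawetz estimate. For Klein--Gordon equations, hyperbolic coordinates go back to \cite{K}.

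For $(\ref{1.1})$, the hyperbolic energy is bounded but does not decay, since it includes the rest mass of the solution. We would like to subtract the rest mass, but a real field has no conserved charge. However, after multiplying $u$ by a constant, the cubic equation agrees with the sinh--Gordon equation up to terms of order five. The classical B\"acklund transformation of that equation \cite{RS} provides a charge. Subtracting it leaves a modified energy $\mathcal E(\rho)$ that controls the left side of $(\ref{1.3})$, and $\rho\mathcal E$ is decreasing up to errors. Conserved quantities of this kind were used at low regularity in \cite{KT} and \cite{KVZ}.

The main error has order six. Estimating it by the size of the solution alone would require a polynomial rate of decay to start with, which is not available. Instead we use an interaction Morawetz estimate. For the Schr\"odinger equation such estimates were proved in \cite{CGT} and \cite{PV}. They were combined with modified energies for small, nonlocalized data in \cite{IT}. For $(\ref{1.1})$, the derivative of the interaction potential contains a term without a sign. We show that, after averaging in space and time, the conservation laws bound this term by the positive ones.

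Section two contains the Morawetz estimate. In section three we derive local estimates and prove Theorem $\ref{t1.2}$. The modified energy is constructed in section four, and the sextic error is estimated in section five. Section six completes the proof of Theorem $\ref{t1.1}$.

\section{Interaction Morawetz estimate}
For use in hyperbolic coordinates, we allow a slowly varying coefficient. Fix $p>1$ and $\gamma>0$. Let $g(u)=u+\gamma|u|^{p-1}u$ and $\mathcal G(u)=\int_0^ug$. Let $T\ge10$ and $T^{-1}\le\epsilon\lesssim1$. In this section and the next, $u\not\equiv0$ solves
\begin{equation}\label{2.1}
u_{tt}-u_{xx}+\mu(t)g(u)=0,\qquad e^{-2}\le\mu\le e^2,\qquad|\mu'|\lesssim T^{-1},
\end{equation}
and satisfies
\begin{equation}\label{2.2}
\sup_{t\in\mathbf R}\big(\|u\|_{H^1}+\|u_t\|_{L^2}\big)\lesssim1,\qquad \sup_{|t|\le T}\int(u_x^2+u^4)\,dx\lesssim\epsilon.
\end{equation}
In particular $|u|\lesssim1$. Implicit constants never depend on $T$ or $\epsilon$. Write $\partial_\pm=\partial_t\pm\partial_x$ and $u_\pm=\partial_\pm u$.

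Convolve $\langle P\rangle^{-10}$, $P\in\mathbf R^2$, with a nonzero, nonnegative Schwartz function whose Fourier transform has compact support. After normalizing, this gives a kernel $k$ with
\[
\int k=1,\qquad k\sim\langle P\rangle^{-10},\qquad|\partial^\alpha k|\lesssim_\alpha k,
\]
and $\hat k$ has compact support. For $R\ge1$, let $\ol h$ be the spacetime convolution of $h$ with $R^{-2}k(P/R)$. Then
\begin{equation}\label{2.3}
|\partial^\alpha\ol h|\lesssim R^{-|\alpha|}\ol{|h|}.
\end{equation}
In this section, constants are independent of $R$ unless marked otherwise. Define
\begin{equation}
\begin{gathered}
m=\ol{u^2},\qquad q=\ol{\mu|u|^{p+1}},\qquad G=\ol{\mu\mathcal G(u)},\\
X=\ol{u_t^2},\qquad Y=\ol{u_x^2},\qquad j=\ol{u_tu_x},\\
\Lambda=\tfrac12(X-Y)-G,\qquad
\Gamma=XY-j^2=\tfrac14\big(\ol{u_+^2}\;\ol{u_-^2}-(\ol{u_+u_-})^2\big)\ge0.
\end{gathered}
\end{equation}
Computing $\partial_+\partial_-(u^2)$ from the equation gives
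\begin{equation}\label{2.5}
\Lambda=\tfrac14\partial_+\partial_-m+c_pq,\qquad c_p=\gamma\Big(\frac12-\frac1{p+1}\Big)>0.
\end{equation}
Hence, for $R$ large,
\begin{equation}\label{2.6}
G\sim m,\qquad 2G+\Lambda\sim m,\qquad X-Y=\ol{u_+u_-}\sim m,\qquad q+|\Lambda|\lesssim m.
\end{equation}

To each point $P$ we attach a direction. Suppose that $\ol{u_+^2}\ge\ol{u_-^2}$ at $P$. Set
\begin{equation}\label{2.7}
\theta=\frac{\ol{u_+u_-}(P)}{\ol{u_+^2}(P)}\in(0,1],\qquad v=\frac{1-\theta}{1+\theta},\qquad r=u_x-vu_t.
\end{equation}
In the opposite case make the same definitions after reflecting $x$, so that $v$ changes sign. The numbers $\theta$ and $v$ are held fixed when differentiating. In the case $(\ref{2.7})$ we have $u_--\theta u_+=-(1+\theta)r$. Thus in either case, at $P$,
\begin{equation}\label{2.8}
\theta\sim\frac mX,\qquad \ol{r^2}\sim d^2,\qquad\text{where } d=(\Gamma/X)^{1/2}.
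\end{equation}

\begin{lemma}\label{l2.1}
At every point,
\begin{equation}\label{2.9}
\partial_+G\,\partial_-G\le C\big(R^{-2}\Gamma+|\nabla_{t,x}\Lambda|^2+T^{-1}m^2\big).
\end{equation}
\end{lemma}
\emph{Proof:} By reflection we may assume $(\ref{2.7})$. Put $\tilde r=u_--\theta u_+$. The equation gives $\frac12\partial_+\ol{u_-^2}+\partial_-G=\ol{\mu'\mathcal G}$. Since $u_-^2=\theta u_+u_-+u_-\tilde r$ and $\ol{u_+u_-}=2(G+\Lambda)$, the identity
\begin{equation}\label{2.10}
\partial_-G=-\theta\,\partial_+(G+\Lambda)-\tfrac12\partial_+\ol{u_-\tilde r}+\ol{\mu'\mathcal G}
\end{equation}
holds on all of $\mathbf R^2$. Now $u_-\tilde r=\theta u_+\tilde r+\tilde r^2$. So by $(\ref{2.3})$ and $(\ref{2.8})$, at $P$,
\[
|\partial_+\ol{u_-\tilde r}|\lesssim R^{-1}\big(\theta\,\Gamma^{1/2}+\Gamma/X\big).
\]
Multiply $(\ref{2.10})$ by $\partial_+G$, and use $|\partial_+G|\lesssim m/R\lesssim X/R$. This gives
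\[
\partial_+G\,\partial_-G\le-\theta(\partial_+G)^2+C\theta|\partial_+G|\big(|\partial_+\Lambda|+R^{-1}\Gamma^{1/2}\big)+CR^{-2}\Gamma+CT^{-1}m^2.
\]
Young's inequality proves $(\ref{2.9})$. $\Box$

\begin{theorem}[Interaction Morawetz estimate]\label{t2.2}
Let $I=[0,3T/4]$. If $R$ is sufficiently large, independently of $T$ and $\epsilon$, then
\begin{equation}\label{2.11}
\int_I\int\big(\Gamma+mq+\Lambda^2\big)\,dx\,dt\lesssim_R\epsilon^{1/2}.
\end{equation}
\end{theorem}
\emph{Proof:} By $(\ref{2.2})$ and the decay of $k$,
\begin{equation}\label{2.12}
\|j(t)\|_{L^1}+\|m(t)\|_{L^2}\lesssim_R\epsilon^{1/2}\qquad\text{for }|t|\le9T/10,
\end{equation}
and both norms are $O(1)$ for all $t$. Let $e=\frac12(X+Y)+G$ and $\tau=\frac12(X+Y)-G$. The local conservation laws are
\[
e_t-j_x=\ol{\mu'\mathcal G},\qquad j_t-\tau_x=0.
\]
Define the interaction potential
\begin{equation}
M(t)=\iint_{x<x'}j(t,x)\,e(t,x')\,dx\,dx'.
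\end{equation}
On $I$ we have $|M|\lesssim_R\epsilon^{1/2}$. Since $e\tau-j^2=\Gamma+\Lambda^2+2G\Lambda$, formula $(\ref{2.5})$ gives
\begin{equation}\label{2.14}
\frac{dM}{dt}=\int\Big(\Gamma+\Lambda^2+2c_pGq+\frac12G\,\partial_+\partial_-m\Big)dx+O_R\big(T^{-1}\epsilon^{1/2}\big).
\end{equation}
Integrate over $I$, and integrate the last term by parts. The boundary terms are $O_R(\epsilon)$ by $(\ref{2.3})$ and $(\ref{2.12})$. Therefore
\begin{equation}\label{2.15}
\int_I\int(\Gamma+\Lambda^2+2c_pGq)\le\frac12\int_I\int(G_tm_t-G_xm_x)+O_R(\epsilon^{1/2}).
\end{equation}

Next, $\ol{\mu u^2}=2G-\frac{2\gamma}{p+1}q$. Because $|\mu'|\lesssim T^{-1}$,
\[
\nabla_{t,x}m=\mu^{-1}\nabla_{t,x}\Big(2G-\frac{2\gamma}{p+1}q\Big)+O_R(T^{-1}m_1),\qquad m_1=\langle P\rangle^{-9}*u^2.
\]
Here $\|m_1(t)\|_{L^2}\lesssim1$. It follows from $(\ref{2.3})$ and Lemma $\ref{l2.1}$ that
\begin{equation}\label{2.16}
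G_tm_t-G_xm_x\le C\big(R^{-2}\Gamma+R^{-2}Gq+|\nabla_{t,x}\Lambda|^2\big)+C_RT^{-1}mm_1.
\end{equation}
The integral of the last term is $O_R(\epsilon^{1/2})$.

Finally, the spacetime Fourier transform of $\Lambda$ is supported in a ball of radius $O(1/R)$. So $\nabla_{t,x}\Lambda$ is the convolution of $\Lambda$ with a Schwartz kernel of $L^1$ norm $O(1/R)$. Split $\Lambda$ into its parts with $t\in I$ and $t\notin I$. For the second part use $|\Lambda|\lesssim m$, $(\ref{2.12})$, and the decay of that kernel. We obtain
\[
\int_I\int|\nabla_{t,x}\Lambda|^2\le CR^{-2}\int_I\int\Lambda^2+C_R\,\epsilon.
\]
For $R$ large, all terms carrying $R^{-2}$ are absorbed by the left side of $(\ref{2.15})$. $\Box$

\section{Local estimates}
Fix $R$ from now on. For $h\ge0$, the bounds on $k$ imply that $\ol h$ is slowly varying:
\begin{equation}\label{3.1}
\ol h(P')\lesssim\langle P-P'\rangle^{10}\,\ol h(P).
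\end{equation}
The function $\Gamma$ is a double average of $\frac12\big(u_t(P_1)u_x(P_2)-u_x(P_1)u_t(P_2)\big)^2$. So it satisfies $(\ref{3.1})$ with exponent $20$. In particular, integrals of these quantities are comparable to sums over a lattice.

For $P=(t_P,x_P)$ let $B_P=[x_P-1,x_P+1]$ and $Q_P=[t_P-1,t_P+1]\times B_P$. Set
\[
\lambda=(Xm)^{1/4},\qquad\text{so that}\quad m\lesssim\lambda^2\lesssim X.
\]

\begin{lemma}\label{l3.1}
If $f_{tt}-f_{xx}=h$, then for $|t-t_P|\le1$,
\begin{equation}\label{3.2}
\|f(t)\|_{L^2(B_P)}+\|f_t(t)\|_{H^{-1}(B_P)}\lesssim\big(\ol{f^2}+\ol{h^2}\big)^{1/2}(P).
\end{equation}
If $D=\nu^{-1}\partial_x$ with $\nu\sim1$, the same bound holds for
\[
\|(1+D)^{-1}f_t(t)\|_{L^2(B_P)}+\|(1-D^2)^{-1}f_t(t)\|_{H^1(B_P)}.
\]
\end{lemma}
\emph{Proof:} Let $\kappa$ be a smooth cutoff equal to one near $Q_P$. Then
\[
(\partial_t^2-\partial_x^2)(\kappa f)=\kappa h+2\partial_t(\kappa_tf)-2\partial_x(\kappa_xf)-(\kappa_{tt}-\kappa_{xx})f.
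\]
The energy estimate in $L^2\times H^{-1}$ for the pair $(\kappa f,\partial_t(\kappa f)-2\kappa_tf)$ proves $(\ref{3.2})$. For the second statement, decompose $f_t$ by a unit partition of unity in $x$. Then sum, using $(\ref{3.1})$ and the exponential decay of the kernels. $\Box$\vspace{3mm}

Apply the lemma to $u$, $u_x$ and $u_t$, and use $\|u\|_{L^\infty}^2\lesssim\|u\|_{L^2}\|u\|_{H^1}$ on $B_P$. For $|t-t_P|\le1$ this gives
\begin{equation}\label{3.3}
\begin{gathered}
\|u\|_{L^2(B_P)}\lesssim m(P)^{1/2},\qquad\|u\|_{L^\infty(B_P)}\lesssim\lambda(P),\\
\|u_x\|_{L^2(B_P)}+\|u_t\|_{L^2(B_P)}\lesssim X(P)^{1/2}.
\end{gathered}
\end{equation}

\noindent\emph{Proof of Theorem $\ref{t1.2}$:} Take $\mu=\gamma=1$ and $\epsilon\sim1$. Then $(\ref{2.2})$ holds for every $T$. By translation in time, Theorem $\ref{t2.2}$ gives $\iint_{\mathbf R^2}mq\lesssim1$. By $(\ref{3.3})$ and $X\lesssim1$,
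\[
\iint_{Q_P}|u|^{p+5}\lesssim\lambda^4q(P)\lesssim mq(P).
\]
Summing over $P\in\mathbf Z^2$ proves the spacetime bound. The energy bound makes $u$ uniformly continuous on $\mathbf R^2$, so the limit in $(\ref{1.4})$ follows. $\Box$\vspace{3mm}

Since $d^2\le Y$ and $vu_t=u_x-r$, we always have
\begin{equation}\label{3.4}
v^2\lambda^2+d^2\lesssim v^2X+d^2\lesssim Y,
\end{equation}
and $Y\lesssim\epsilon$ for $|t|\le9T/10$. The next lemma improves this bound when $d$ is small. The reason is that a solution close to a plane wave cannot have its kinetic energy concentrated on a short interval.

\begin{lemma}\label{l3.2}
For every $L\ge1$, at every point with $|t|\le9T/10$,
\begin{equation}\label{3.5}
v^2\lambda^2\lesssim\frac\epsilon L+L^{54}\big(d^2+T^{-2}X\big).
\end{equation}
\end{lemma}
\emph{Proof:} By $(\ref{3.4})$ we may assume that $L$ is large. Call the point $P$, assume $(\ref{2.7})$ there, and let a subscript $0$ denote values at $P$.

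If $m_0\le L^{-2}X_0$, then $X_0\lesssim Y_0$ by $(\ref{2.6})$. So $\lambda_0^2\le X_0/L\lesssim\epsilon/L$, which suffices.

Next let $\delta=d_0X_0^{-1/2}+T^{-1}$. If $|v|\le L^{27}\delta$, then $(\ref{3.5})$ follows from $\lambda_0^2\lesssim X_0$. It remains to treat the case
\begin{equation}\label{3.6}
X_0\le L^2m_0,\qquad\delta\le L^{-27}|v|.
\end{equation}
In this case $\theta\gtrsim L^{-2}$.

Consider the segment $t=t_P$, $|x-x_P|\le L^2$. On it, $(\ref{3.1})$ gives
\[
\ol{r^2}\lesssim L^{20}\delta^2X_0,\qquad \ol{(|u|+|u_-|)|r|}+T^{-1}m\lesssim L^{20}\delta X_0.
\]
Recall that $(\partial_--\theta\partial_+)u=-(1+\theta)r$. Using the chain rule, $(\ref{2.3})$ and $(\ref{2.5})$, and then $(\ref{2.10})$, we find that each of
\[
(\partial_--\theta\partial_+)G,\qquad(\partial_--\theta\partial_+)\Lambda,\qquad\partial_-G+\theta\partial_+(G+\Lambda)
\]
is $O(L^{20}\delta X_0)$ on the segment. Subtracting the first from the third bounds $\theta\partial_+(2G+\Lambda)$. The first two then bound $\partial_-(2G+\Lambda)$. Hence
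\[
|\partial_x(2G+\Lambda)|\lesssim L^{22}\delta X_0.
\]
By $(\ref{3.6})$, the variation of $2G+\Lambda$ along the segment is $O(L^{26}\delta m_0)=O(m_0/L)$. So by $(\ref{2.6})$, $X\gtrsim m\sim m_0$ on the whole segment. Also $\ol{r^2}\lesssim L^{-32}v^2m_0$ there. Therefore
\[
Y\ge\tfrac12v^2X-\ol{r^2}\gtrsim v^2m_0
\]
on the segment. Since $\int Y\,dx\lesssim\epsilon$, we get $L^2v^2m_0\lesssim\epsilon$. Finally $\lambda_0^2\le Lm_0$, so $v^2\lambda_0^2\lesssim\epsilon/L$. $\Box$

\section{Hyperbolic coordinates: the modified energy}
From now on $u\not\equiv0$ is as in Theorem $\ref{t1.1}$, and constants may depend on $u$. Let $\varphi=\sqrt6\,u$ and $\pi=\partial_\rho\varphi$. In the coordinates $(\rho,y)$,
\begin{equation}\label{4.1}
\pi_\rho+\frac\pi\rho-D^2\varphi+\sinh\varphi=F(\varphi),\qquad F(\varphi)=\sinh\varphi-\varphi-\frac{\varphi^3}6.
\end{equation}
Note that $\partial_\rho D=D\partial_\rho-\rho^{-1}D$. The differential identities below are computed for smooth data. In integrated form they extend to $H^1\times L^2$ data by approximation.

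The solution is supported in $|x|\le t-1$ for $t\ge t_0$. So it has compact support and finite energy on each $\mathcal H_\rho$ with $\rho\ge t_0$. The function $U=\rho^{1/2}\varphi$ solves
\[
U_{\rho\rho}-\rho^{-2}U_{yy}+\Big(1+\frac1{4\rho^2}\Big)U+\frac{U^3}{6\rho}=0.
\]
All coefficients in its energy are nonincreasing in $\rho$, so that energy is nonincreasing. Thus
\begin{equation}\label{4.2}
\sup_{\rho\ge t_0}\int\big(\pi^2+(D\varphi)^2+\varphi^2\big)\,d\ell\lesssim1.
\end{equation}

To apply the previous sections near $\rho=T$, where $T$ is large, set
\begin{equation}
s=T\ln(\rho/T),\qquad z=Ty,\qquad\nu=\rho/T.
\end{equation}
Then $D=\nu^{-1}\partial_z$, $\partial_\rho=\nu^{-1}\partial_s$, and $d\ell\,d\rho=\nu^2\,dz\,ds$. For $|s|\le T$, the function $\varphi$ solves $(\ref{2.1})$ in the variables $(s,z)$, with $p=3$, $\gamma=1/6$ and $\mu=\nu^2=e^{2s/T}$. Continue $\mu$ by constants for $|s|\ge T$, and continue $\varphi$ as a solution to that equation. By $(\ref{4.2})$, the hypothesis $(\ref{2.2})$ holds with $\epsilon\sim1$, uniformly in $T$. The averages $m,q,X,\dots$ now refer to this solution.

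Write $c_f=\cosh(f/2)$ and $s_f=\sinh(f/2)$. On each $\mathcal H_\rho$, define the B\"acklund transform $\psi$ by
\begin{equation}\label{4.4}
D\psi+\sigma=-\pi,\qquad\sigma=2c_\varphi s_\psi,
\end{equation}
with $\psi=0$ to the left of the support of $\pi$. We have $\sigma=b\psi$ with $b\ge1$. Hence $|\psi|\le K*|\pi|$, where $K(\ell)=e^{-\ell}1_{\ell>0}$. So $\psi$ exists on the whole line, it is bounded in $H^1(d\ell)$ uniformly in $\rho$, and $b\lesssim1$.

\begin{lemma}\label{l4.1}
If $|s_P|\le T-1$ and $|s-s_P|\le1$, then
\begin{equation}\label{4.5}
\|\psi\|_{L^2(B_P)}\lesssim m(P)^{1/2},\qquad\|\psi\|_{L^\infty(B_P)}\lesssim\lambda(P).
\end{equation}
Moreover, $\sup_{\mathcal H_\rho}(|\varphi|+|\psi|)\to0$ as $\rho\to\infty$.
\end{lemma}
\emph{Proof:} Let $\psi_0=-(1+D)^{-1}\pi$. Lemma $\ref{l3.1}$ gives $\|\psi_0\|_{L^2(B_P)}\lesssim m^{1/2}$. Then $(\ref{3.3})$ gives $\|D\psi_0\|_{L^2(B_P)}\lesssim X^{1/2}$. So $(\ref{4.5})$ holds for $\psi_0$. Since $(D+b)(\psi-\psi_0)=(1-b)\psi_0$, we have $|\psi-\psi_0|\lesssim K*|\psi_0|$. With $(\ref{3.1})$ this proves $(\ref{4.5})$.

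Since $t\ge\rho$ on $\mathcal H_\rho$, Theorem $\ref{t1.2}$ shows that $\sup_{\mathcal H_\rho}|\varphi|\to0$. Therefore $m$ and $\lambda\lesssim m^{1/4}$ tend to zero as $T\to\infty$, uniformly for $|s|\le9T/10$. Now apply $(\ref{4.5})$ at $s=0$. $\Box$\vspace{3mm}

Let $w=c_\varphi c_\psi-1\ge0$. Define the sinh--Gordon energy, the charge, and the modified energy by
\begin{equation}
\begin{gathered}
H=\int\Big(\frac{\pi^2}2+\frac{(D\varphi)^2}2+\cosh\varphi-1\Big)d\ell,\\
N=4\int w\,d\ell,\qquad\mathcal E=H-N.
\end{gathered}
\end{equation}
Substituting $(\ref{4.4})$ for $\pi$ gives
\begin{equation}\label{4.7}
\mathcal E=\int\Big(\frac{(D\varphi)^2}2+\frac{(D\psi)^2}2+4(c_\varphi-1)Dc_\psi+2w^2\Big)d\ell.
\end{equation}
We have $w=\frac18(\varphi^2+\psi^2)+O(\varphi^4+\psi^4)$, and the third term is $O(|\psi|\varphi^2|D\psi|)$. So by Lemma $\ref{l4.1}$, for large $\rho$,
\begin{equation}\label{4.8}
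\mathcal E\sim\int\big((D\varphi)^2+(D\psi)^2+\varphi^4+\psi^4\big)\,d\ell\lesssim1.
\end{equation}

Let $\mathcal A=D+1+w$, and put
\[
\zeta=\mathcal A^{-1}\sigma,\qquad\eta=(\mathcal A^*)^{-1}\sigma.
\]
Since $w\ge0$, the kernels of these inverses are dominated by $K$ and its reflection.

\begin{lemma}\label{l4.2}
The modified energy satisfies
\begin{equation}\label{4.9}
\frac d{d\rho}(\rho\mathcal E)=-\int(D\zeta)^2d\ell+\int w(4w-\sigma\zeta-\zeta D\zeta)\,d\ell+\rho\int F(\varphi)(\pi+\eta)\,d\ell.
\end{equation}
\end{lemma}
\emph{Proof:} Define $\chi$ by
\begin{equation}\label{4.10}
\psi_\rho=-D\varphi+2s_\varphi c_\psi+\chi.
\end{equation}
Differentiating $(\ref{4.4})$ in $\rho$ gives
\[
D\psi_\rho-\rho^{-1}D\psi+s_\varphi s_\psi\pi+c_\varphi c_\psi\psi_\rho=-\pi_\rho.
\]
By $(\ref{4.10})$ and $(\ref{4.4})$, the left side equals $-D^2\varphi+\sinh\varphi+\mathcal A\chi-\rho^{-1}D\psi$. Comparing with $(\ref{4.1})$,
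\begin{equation}\label{4.11}
\mathcal A\chi=-F(\varphi)-\rho^{-1}\sigma.
\end{equation}
The equations $(\ref{4.4})$ and $(\ref{4.10})$ also give $4w_\rho=-4D(s_\varphi s_\psi)+\sigma\chi$. Since $d\ell=\rho\,dy$,
\[
\frac{dN}{d\rho}=\frac N\rho+\int\sigma\chi\,d\ell,\qquad
\frac{dH}{d\rho}=\frac H\rho-\frac1\rho\int\big(\pi^2+(D\varphi)^2\big)d\ell+\int F\pi\,d\ell.
\]
Therefore, by $(\ref{4.11})$,
\[
\frac d{d\rho}(\rho\mathcal E)=2\mathcal E-\int\big(\pi^2+(D\varphi)^2\big)d\ell+\int\sigma\zeta\,d\ell+\rho\int F(\pi+\eta)\,d\ell.
\]
By $(\ref{4.4})$ and $(\ref{4.7})$, the first two terms add up to $\int(4w^2-\sigma^2)\,d\ell$. Finally, $\sigma=D\zeta+(1+w)\zeta$ implies
\[
\int(\sigma\zeta-\sigma^2)\,d\ell=-\int\big((D\zeta)^2+w\zeta D\zeta+w\sigma\zeta\big)d\ell.
\]
This proves $(\ref{4.9})$. $\Box$\vspace{3mm}

For large $T$, introduce the parameters
\begin{equation}\label{4.12}
\epsilon=\frac1T+\sup_{|s|\le T}\mathcal E,\qquad a=T^{-1/3}+\sup_{|s|\le T}(|\varphi|+|\psi|)+\sup_{|s|\le9T/10}\lambda.
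\end{equation}
By $(\ref{4.8})$, the hypothesis $(\ref{2.2})$ holds with this $\epsilon$. We claim that
\begin{equation}\label{4.13}
\lim_{T\to\infty}a=0,\qquad a\lesssim\epsilon^{1/3}.
\end{equation}
The limit follows from Lemma $\ref{l4.1}$ and its proof. The inequality $\|f\|_{L^\infty}^3\lesssim\|f\|_{L^4}^2\|Df\|_{L^2}$ bounds $\varphi$ and $\psi$ by $\epsilon^{1/3}$. Then $X\lesssim m+Y\lesssim\epsilon^{2/3}$ for $|s|\le9T/10$, which bounds $\lambda$. Also $m\lesssim a^2$ and $q\lesssim a^4$ in that region.

\begin{lemma}\label{l4.3}
For $T\le\rho_1\le\rho_2\le2T$,
\begin{equation}\label{4.14}
\rho_2\mathcal E(\rho_2)-\rho_1\mathcal E(\rho_1)\le CTa\epsilon+\int_{\rho_1}^{\rho_2}\rho\int F(\varphi)(\pi+\eta)\,d\ell\,d\rho.
\end{equation}
\end{lemma}
\emph{Proof:} Since $\zeta=\sigma-D\zeta-w\zeta$,
\[
w(4w-\sigma\zeta-\zeta D\zeta)=w(4w-\sigma^2)+w(\sigma-\zeta)D\zeta+w^2\sigma\zeta.
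\]
We have $|\sigma|+|\zeta|\lesssim a$, so the middle term is at most $(D\zeta)^2+Ca^2w^2$. Expanding the first term, we see that the first two integrals in $(\ref{4.9})$ add up to at most
\[
\frac1{16}\int(\varphi^4-\psi^4)\,d\ell+Ca^2\epsilon.
\]

The quartic integral oscillates. Let $\Theta=\int(\varphi^2+\psi^2)\varphi\psi\,d\ell$, so that $|\Theta|\lesssim\epsilon$. By $(\ref{4.4})$, $(\ref{4.10})$ and $(\ref{4.11})$,
\[
\|\varphi_\rho+\psi\|_{L^2}+\|\psi_\rho-\varphi\|_{L^2}\lesssim\epsilon^{1/2}.
\]
Also $\|(|\varphi|+|\psi|)^3\|_{L^2}\lesssim a\epsilon^{1/2}$. Hence
\[
\frac{d\Theta}{d\rho}=\int(\varphi^4-\psi^4)\,d\ell+O(a\epsilon).
\]
Integrating in $\rho$ proves $(\ref{4.14})$, because $Ta\ge1$. $\Box$

\section{Estimates on the sextic term}
\begin{theorem}\label{t5.1}
For $T\le\rho_1\le\rho_2\le2T$ and every $L\ge1$,
\begin{equation}\label{5.1}
\frac1T\Big|\int_{\rho_1}^{\rho_2}\rho\int F(\varphi)(\pi+\eta)\,d\ell\,d\rho\Big|\lesssim a\epsilon+L^{-1/2}\epsilon+L^{27}a^2\epsilon^{1/2}.
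\end{equation}
\end{theorem}
\emph{Proof:} In the variables $(s,z)$, the region of integration is a strip $S=[s_1,s_2]\times\mathbf R$ with $0\le s_1\le s_2\le T\ln2$. Let $\vartheta_n$, $n\in\mathbf Z^2$, be a partition of unity formed by translates of one smooth function, with $\vartheta_n$ supported in $Q_n$. Sums run over those $n$ for which $Q_n$ meets $S$. Inside a sum, the quantities $m,q,X,Y,\Gamma,\lambda,d,v$ are evaluated at $n$. By Theorem $\ref{t2.2}$, $(\ref{3.1})$ and $(\ref{2.2})$,
\begin{equation}\label{5.2}
\sum_n(\Gamma+mq)\lesssim\epsilon^{1/2},\qquad\sum_n(Y+q)\lesssim T\epsilon.
\end{equation}
We will repeatedly use $|\varphi|\lesssim\lambda$ on $Q_n$ and $\iint_{Q_n}\varphi^4\lesssim q$.

First we remove the nonlinear part of $\eta$. Let $J=(1-D^2)^{-1}$. We have
\[
(1-D)\eta=\sigma-w\eta,\qquad(1+D)\psi=-\pi-(\sigma-\psi).
\]
Therefore
\[
\eta+J\pi=(1-D)^{-1}\big[\sigma-\psi-w\eta-(1+D)^{-1}(\sigma-\psi)\big].
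\]
Here $|\sigma-\psi|+|w\eta|\lesssim(\varphi^2+\psi^2)(|\psi|+|\eta|)$. By $(\ref{3.1})$, $(\ref{3.3})$ and $(\ref{4.5})$, it follows that $|\eta|\lesssim\lambda$ and $|\eta+J\pi|\lesssim\lambda m$ on $Q_n$. Since $|F|\lesssim|\varphi|^5$, the contribution of $\eta+J\pi$ to $(\ref{5.1})$ is bounded by
\begin{equation}\label{5.3}
\sum_n\lambda^2mq\lesssim a^2\epsilon^{1/2}.
\end{equation}
Next, $\pi-J\pi=-D^2J\pi$. After an integration by parts and a change of variables, what remains is
\begin{equation}
\mathcal I=\iint_S\mu\,\partial_z\big(F(\varphi)\big)\,\alpha\,dz\,ds,\qquad\alpha=DJ\pi.
\end{equation}

On $Q_n$ we express $\alpha$ through $r_n=\varphi_z-v_n\varphi_s$. The equation for $\varphi$ gives
\[
\partial_sr_n=\mu\Big(D\pi+v_n(1-D^2)\varphi+\frac{v_n}6\varphi^3\Big).
\]
Applying $J$,
\begin{equation}\label{5.5}
\alpha=-v_n\varphi+A_n-\frac{v_n}6J(\varphi^3),\qquad A_n=\mu^{-1}J\partial_sr_n.
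\end{equation}
The function $r_n$ solves
\[
(\partial_s^2-\partial_z^2)r_n=-\mu g'(\varphi)r_n+v_n\mu'g(\varphi).
\]
So by Lemma $\ref{l3.1}$ and $(\ref{2.8})$, for $|s-s_n|\le1$,
\begin{equation}\label{5.6}
\|A_n(s)\|_{H^1(B_n)}\lesssim\tilde d,\qquad\tilde d=d+T^{-1}m^{1/2}.
\end{equation}
Insert the partition of unity into $\mathcal I$, and consider the three terms in $(\ref{5.5})$.

For the third term, integrate by parts in $z$. On $Q_n$, both $J(\varphi^3)$ and its $z$ derivative are $O(\lambda m)$. So this contribution is also bounded by $(\ref{5.3})$.

We claim that the second term contributes, for each $n$, at most a constant times
\begin{equation}\label{5.7}
(|v|\lambda+d)\,\lambda^2q^{1/2}\,\tilde d.
\end{equation}
If $|v|\ge1/2$, integrate by parts in $z$, and use $(\ref{5.6})$ with $\|F(\varphi)\|_{L^2(Q_n)}\lesssim\lambda^3q^{1/2}$. If $|v|<1/2$, then $\theta\sim1$, so $X\sim\lambda^2$ by $(\ref{2.8})$. In this case use
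\[
\|\varphi_z\|_{L^2(Q_n)}\lesssim|v|\lambda+d,\qquad\|F'(\varphi)\|_{L^2(Q_n)}\lesssim\lambda^2q^{1/2},\qquad\|A_n\|_{L^\infty(Q_n)}\lesssim\tilde d.
\]
This proves the claim.

For the first term, let $W(\varphi)=\int_0^\varphi f F'(f)\,df=O(\varphi^6)$. Then
\[
-v_n\varphi\,\partial_z\big(F(\varphi)\big)=-v_nW'(\varphi)r_n-v_n^2\,\partial_s\big(W(\varphi)\big).
\]
The first piece contributes $O(|v|\lambda^3q^{1/2}d)$, which is bounded by $(\ref{5.7})$. In the second piece, integrate by parts in $s$. Since $\int\varphi^6\,dz\lesssim a^2\epsilon$, the boundary terms and the term containing $\mu'$ total $O(a^2\epsilon)$. We are left with
\begin{equation}\label{5.8}
\iint_S\mu\,W(\varphi)\sum_nv_n^2\,\partial_s\vartheta_n\,dz\,ds.
\end{equation}
Because $\sum\partial_s\vartheta_n=0$, on $Q_n$ the sum involves only differences $v_{n'}^2-v_n^2$ with $|n-n'|\lesssim1$. The identity $r_n-r_{n'}=(v_{n'}-v_n)\varphi_s$ and slow variation give
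\[
|v_n-v_{n'}|\lesssim dX^{-1/2}\lesssim d/\lambda.
\]
Also $\iint_{Q_n}\varphi^6\lesssim\lambda^4q^{1/2}$. Thus the part of $(\ref{5.8})$ on $Q_n$ is bounded by a constant times
\[
\Big(|v|+\frac d\lambda\Big)\frac d\lambda\,\lambda^4q^{1/2},
\]
and this is again at most $(\ref{5.7})$.

It remains to sum $(\ref{5.7})$. By $(\ref{3.4})$ and $(\ref{5.2})$, the term $T^{-1}m^{1/2}$ in $\tilde d$ contributes
\[
\lesssim T^{-1}a^3\sum_nY^{1/2}q^{1/2}\lesssim a^3\epsilon.
\]
For the term $d$, observe that $\lambda^2q^{1/2}d=(\Gamma mq)^{1/2}$. Since $d^2m\lesssim\Gamma$ and $q\lesssim a^4$,
\[
\sum_nd\,(\Gamma mq)^{1/2}\lesssim a^2\sum_n\Gamma\lesssim a^2\epsilon^{1/2}.
\]
Finally, by Lemma $\ref{l3.2}$, $(\ref{5.2})$ and $T^{-2}\lesssim a^4$,
\[
\sum_nv^2\lambda^2mq\lesssim\Big(\frac\epsilon L+L^{54}a^4\Big)\epsilon^{1/2}.
\]
The Cauchy--Schwarz inequality then gives
\[
\sum_n|v|\lambda\,(\Gamma mq)^{1/2}\lesssim L^{-1/2}\epsilon+L^{27}a^2\epsilon^{1/2}.
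\]
This completes the proof of $(\ref{5.1})$. $\Box$

\section{Decay}
\emph{Proof of Theorem $\ref{t1.1}$:} By Lemma $\ref{l4.3}$ and Theorem $\ref{t5.1}$, for $T$ large, $T\le\rho_1\le\rho_2\le2T$, and $L\ge1$,
\begin{equation}\label{6.1}
\rho_2\mathcal E(\rho_2)\le\rho_1\mathcal E(\rho_1)+CT\big(a\epsilon+L^{-1/2}\epsilon+L^{27}a^2\epsilon^{1/2}\big).
\end{equation}

First use only that $\epsilon\lesssim1$ and $a\to0$. Letting $L\to\infty$ slowly, the last term in $(\ref{6.1})$ is $o(T)$. Hence $\mathcal E(2T)\le\frac12\mathcal E(T)+o(1)$, and so $\mathcal E(\rho)\to0$. It follows that
\[
h(T)=\frac1T+\sup_{\rho\ge T}\mathcal E(\rho)
\]
decreases to zero. By $(\ref{4.12})$ we have $\epsilon\le h(T/3)$.

Next use $a\lesssim\epsilon^{1/3}$, and choose $L=\epsilon^{-1/165}$. With $c=1/330$, the inequality $(\ref{6.1})$ becomes
\begin{equation}\label{6.2}
\rho_2\mathcal E(\rho_2)\le\rho_1\mathcal E(\rho_1)+CT\,h(T/3)^{1+c}.
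\end{equation}
Fix a large dyadic number $\kappa$. For $\rho\ge3\kappa T$, summing $(\ref{6.2})$ over the dyadic intervals between $\rho/\kappa$ and $\rho$ gives
\[
\mathcal E(\rho)\le\kappa^{-1}h(T)+Ch(T)^{1+c}.
\]
Since $h(T)\to0$, we obtain $h(3\kappa T)\le2\kappa^{-1}h(T)$ for all sufficiently large $T$. As $\kappa$ is arbitrary, $h(T)\lesssim_\delta T^{-1+\delta}$ for every $\delta>0$.

Choose $\delta$ so that $(1-\delta)(1+c)>1$. The errors in $(\ref{6.2})$ are then summable over dyadic $T$, and therefore $\rho\,\mathcal E(\rho)$ is bounded. By $(\ref{4.8})$ this proves $(\ref{1.3})$ for large $\rho$. For bounded $\rho$, $(\ref{1.3})$ follows from $(\ref{4.2})$.

The $L^r$ bounds follow by interpolating $(\ref{1.3})$ with $(\ref{4.2})$. The pointwise bound follows from $\|u\|_{L^\infty}^3\lesssim\|u\|_{L^4}^2\|Du\|_{L^2}$. $\Box$

\end{document}
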